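\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Discrete Spherical Means and Simplices]{Discrete Spherical Means and Simplices in Dense Subsets of $\Z^d$, in the Lowest Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\geq 4$, a subset of $\Z^d$ of positive density contains a congruent copy of every large dilate, along an arithmetic progression, of any lattice simplex. The same holds for triangles in $\Z^3$. Earlier theorems needed $d$ to exceed twice the dimension of the simplex. The proofs use rational rotations and a sieve bound in place of Kloosterman sums.
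\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper removes the dimension restrictions from the density theorems that rest on discrete spherical means. We first describe where those restrictions come from.

Let $\mathscr{A}_\lambda$ be the average over $\{y\in\Z^d:|y|=\lambda\}$. Magyar, Stein, and Wainger \cite{MSW} write $\mathscr{A}_\lambda=\mathscr{C}_\lambda+\mathscr{R}_\lambda$, where the symbol of $\mathscr{C}_\lambda$ lives near rational points. Weil's bound for Kloosterman sums gives
\begin{equation}\label{res}
\|\mathscr{R}_\lambda\|_{\ell^2\to\ell^2}\lesssim_\epsilon\lambda^{\frac{3-d}{2}+\epsilon}
\end{equation}
for $d\geq5$, and for $d=4$ with $\lambda^2$ odd \cite{Mag07,Hughes}. This decomposition underlies the improving and sparse bounds of Kesler \cite{Kesler} and Kesler, Lacey, and Mena \cite{KLM}, and the sharp fixed radius bounds of Han and Yang \cite{HY}. The exponent in \eqref{res} vanishes at $d=3$.

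The decomposition also has combinatorial applications. Write $d^*(A)$ for upper Banach density, in $\Z^d$ or in $\R^d$. A \emph{$k$-simplex} is a set of $k+1$ affinely independent points, and a \emph{copy} of a set is its image under an isometry. Bourgain \cite{Bourgain} proves the following; see \cite{HLM} for Banach density.

\begin{theorem}\label{T:B}
Let $\Delta\subset\R^d$ be a $k$-simplex with $k<d$. Every measurable $A\subset\R^d$ with $d^*(A)>0$ contains a copy of $\lambda\Delta$ for all large real $\lambda$.
\end{theorem}

Magyar \cite{Mag08,Mag09} obtains a discrete analogue in high dimensions.

\begin{theorem}\label{T:M}
Let $\Delta\subset\Z^d$ be a $k$-simplex, where $d\geq 2k+5$, or $k=1$ and $d\geq5$. If $A\subset\Z^d$ has positive upper density, there is $q\in\mathbb N$ such that $A$ contains a copy of $q\sqrt m\,\Delta$ for all large integers $m$.
\end{theorem}

Lyall and Magyar \cite{LM} and Bulinski \cite{Bul} extend the case $k=1$ to trees, again for $d\geq5$. Lyall, Magyar, Newman, and Woolfitt \cite{LMNW} treat simplices for $d\geq 2k+3$, which is the lowest threshold known to us. Our main result is the following.

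\begin{theorem}\label{T:main}
Let $d\geq3$ and let $\Delta\subset\Z^d$ be a $k$-simplex, with $k\leq 2$ if $d=3$. For every $\delta>0$ there is $q_0=q_0(\delta,\Delta)$ with the following property. If $A\subset\Z^d$ and $d^*(A)\geq\delta$, then for some positive integer $q\leq q_0$ the set $A$ contains a copy of $q\sqrt m\,\Delta$ for all large $m\in\cM$. Here $\cM$ may be taken to be
\begin{enumerate}
\item[(a)] the set of squares, if $d\geq5$;
\item[(b)] the set of all positive integers, if $d\geq8$ and $4\mid d$;
\item[(c)] the set of positive integers not divisible by $4$, if $d=4$;
\item[(d)] the set of odd squares, if $d=3$.
\end{enumerate}
\end{theorem}

Thus for $d\geq4$ no relation between $k$ and $d$ is needed beyond the unavoidable $k\leq d$. The theorem fails for $d=2$, and the power of $2$ in $m$ must be restricted for $d=3,4$; see Proposition \ref{P:sharp}. When $k=d$ the condition $4\mid d$ in (b) is necessary, since otherwise $\Q^d$ has no similitude of ratio $\sqrt p$ for a prime $p\equiv3\bmod 4$.

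By the Hasse--Minkowski theorem, every $k$-simplex with rational squared edge lengths has a copy in $\Q^{k+3}$, and some have none in $\Q^{k+2}$. Applying (b) in a coordinate subspace therefore gives the conclusion of Theorem \ref{T:M} for all such simplices when $k\geq2$ and $d\geq4\lceil (k+3)/4\rceil$. This is within $3$ of the best possible bound.

For distances in $\Z^3$ we can go beyond integer radii. Call $m\geq2$ \emph{admissible} if $m\not\equiv0,4,7\bmod 8$, and let $\chi_m$ be the character of $\Q(\sqrt{-m})$. For $c>0$ let
\[
\cM_c=\{m\text{ admissible}: L(s,\chi_m)\neq0\text{ for }1-c/\log m\leq s\leq1\}.
\]
If there are no Siegel zeros, then $\cM_c$ contains every admissible $m$ for some $c$. Unconditionally, Landau's theorem \cite[Chapter 11]{MV} gives an absolute $c_0>0$ such that, for every $N$,
\begin{equation}\label{landau}
\text{all admissible } m\in[N,N^2]\setminus\cM_{c_0}\text{ have the same squarefree part.}
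\end{equation}
Part (i) below is our substitute for \eqref{res}.

\begin{theorem}\label{T:three}
Fix $c>0$.
\begin{enumerate}
\item[(i)] For every $\eta>0$ there are $q,r\in\mathbb N$ and probability measures $\nu_m$ on $\{y\in\Z^3:|y|=q\sqrt m\}$ such that
\[
\limsup_{m\in\cM_c,\ m\to\infty}\ \sup_{\dist(\xi,r^{-1}\Z^3)\geq\epsilon}|\widehat{\nu_m}(\xi)|\leq\eta\qquad\forall\epsilon>0 .
\]
\item[(ii)] If $A\subset\Z^3$ and $d^*(A)\geq\delta>0$, there is a positive integer $q\leq q_0(\delta,c)$ such that $q\sqrt m$ is a distance between points of $A$ for all large $m\in\cM_c$.
\end{enumerate}
\end{theorem}

The case $k=d$ of Theorem \ref{T:main} has no counterpart in Theorem \ref{T:B}. We supply one, which to our knowledge is also new.

\begin{theorem}\label{T:eucl}
Theorem \ref{T:B} holds for $k=d\geq3$.
\end{theorem}

Tetrahedra in $\Z^3$ and the radii excluded by Siegel zeros remain open. The measures $\nu_m$ are not uniform, and we claim no improving or maximal inequality for $\mathscr{A}_\lambda$ on $\Z^3$.

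The factor $q$ is usually spent only on congruence obstructions. We also use it to clear the denominators of finitely many rational rotations. In \S2, averaging over such rotations reduces the decay of a symbol to an upper bound for one linear form, in which a constant loss is harmless. A sieve provides that bound in \S3, and \S4 passes from spheres to similitudes. In \S5 further rotations reduce simplices to single edges. The theorems are proved in \S6.

Applying Cauchy--Schwarz at one vertex goes back to \cite{Bourgain}. The passage to a progression on which $A$ is well distributed follows \cite{Mag08,LM,Bul}. Sieve bounds for multiplicative functions along quadratic polynomials are applied to lattice points on spheres by Bourgain, Rudnick, and Sarnak \cite{BRS}, and to CM points, under a hypothesis on Siegel zeros, by Khayutin \cite{Kh}.

\section{Dispersing Spherical Means}

Write $e(t)=e^{2\pi it}$. Until the proof of Theorem \ref{T:eucl}, all random variables take finitely many values, and a \emph{random rotation} takes values in $SO_d(\Q)$. Primes denote independent copies unless we say otherwise. By the Cayley transform, the rational rotations of any rational subspace are dense among its real rotations.

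A \emph{family} is a sequence of random rational numbers, vectors, or matrices, indexed by an infinite set of integers $m$ and having one common denominator. Limits are taken as $m\to\infty$.

A family of vectors $y_m\in\Q^d$ is \emph{$\eta$-dispersed} if there is $r\in\mathbb N$ such that
\[
\limsup|\E\, e(\xi_m\cdot y_m)|\leq\eta\qquad\text{whenever }\xi_m\to\xi\in\R^d\setminus r^{-1}\Z^d .
\]
A family of numbers $Z_m$ is \emph{spread} if there is $C$ such that for every $J$ there is $r\in\mathbb N$ with
\begin{equation}\label{spread}
\limsup\E\Big|\sum_{i=1}^J e(Z_m\,\xi_m\cdot c_i)\Big|^2\leq CJ
\end{equation}
whenever $c_1,\dots,c_J\in\Q^d$, $\xi_m\to\xi\in\R^d$, and $\xi\cdot(c_i-c_j)\notin r^{-1}\Z$ for $i\neq j$. Both properties survive multiplication by a nonzero rational. Let $\Pi=\Q e_1+\Q e_2$.

\begin{lemma}\label{L:outer}
Let $d\geq3$ and $\eta>0$. Take finitely many families $y_m$, and suppose that for each of them $h\cdot y_m$ is spread for all nonzero $h\in\Pi$. Then there is an independent random rotation $O$, whose law does not depend on $m$, such that each $Oy_m$ is $\eta$-dispersed.
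\end{lemma}

\begin{proof}
Let $O=O_1O_2O_3$, where the $O_i$ are independent and uniform on sets of $n_i$ rotations. The values of $O_3$ act only in the plane of $e_1,e_2$, and those of $O_2$ only in the plane of $e_2,e_3$. Then
\[
(O_2-O_2')(O_3-O_3')y=(h\cdot y)(O_2-O_2')e_2,\qquad h=(O_3-O_3')^Te_2\in\Pi,
\]
and $h=0$ with probability $1/n_3$. Apply Cauchy--Schwarz to duplicate $O_2$, and again to duplicate $O_3$. For any $\zeta\in\R^d$ this gives
\begin{equation}\label{twice}
|\E\,e(\zeta\cdot O_2O_3y_m)|^4\leq\E_{h,y_m}\big|\E_{O_2}e\big((h\cdot y_m)\,\zeta\cdot O_2e_2\big)\big|^2 .
\end{equation}

Fix $O_3$ with $n_3$ large. Let $C$ be valid in \eqref{spread} for all the given families and all nonzero values of $h$. Next fix $O_2$ with $n_2/C$ large, and let $r_1$ be valid in \eqref{spread} for $J=n_2$. Suppose that $\zeta_m\to\zeta$ and
\begin{equation}\label{good}
\zeta\cdot c\notin r_1^{-1}\Z\quad\text{for every nonzero value $c$ of }(O_2-O_2')e_2 .
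\end{equation}
Then the upper limit of \eqref{twice} along $\zeta_m$ is at most $1/n_3+C/n_2$.

By density, we can choose the values of $O_1$ so that, for each such $c$, any $d$ of the $n_1$ vectors $O_1c$ are linearly independent. There is then an $r$ such that, if $\xi\notin r^{-1}\Z^d$, fewer than $d$ of the numbers $\xi\cdot O_1c$ lie in $r_1^{-1}\Z$. So $\zeta=O_1^T\xi$ violates \eqref{good} with probability at most $dn_2^2/n_1$. Take $n_1$ large.
\end{proof}

\section{New Decay Properties for Spherical Means on $\Z^3$}

In this section we show that linear forms on lattice spheres in $\Z^3$ are spread. We use the following case of Henriot's uniform version of the Nair--Tenenbaum theorem \cite[Theorem 5 and its erratum]{Hen}, with the sum of local densities bounded by its Euler product. Here $v_p$ is the $p$-adic valuation and $\Z_p$ has measure one.

\begin{theorem}\label{T:H}
Let $F\geq0$ be multiplicative with $F(p^j)\leq(j+1)^2$. Let $P\in\Z[t]$ be a primitive quadratic with nonzero discriminant and coefficients of size at most $Y^{B}$. Then, for $Y$ large in terms of $B$,
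\[
\sum_{\substack{Y<t\leq2Y\\ P(t)\neq0}}F(|P(t)|)\lesssim_B Y\prod_{2<p\leq Y}\int_{\Z_p}F(p^{v_p(P(t))})\,dt .
\]
\end{theorem}

\begin{lemma}\label{L:sieve}
Let $D=D_m\to\infty$ be integers, let $F=F_m$ be as in Theorem \ref{T:H}, and put
\[
\gamma_p=\int_{\Z_p}F(p^{v_p(D-x^2)})\,dx .
\]
Let $Z_m$ be random integers with $\mathbb P(Z_m^2\geq D)\to0$ and, uniformly in $m$,
\begin{equation}\label{major}
\mathbb P(Z_m=n)\lesssim\frac{F(D-n^2)}{\sqrt D\prod_{p\leq D}\gamma_p}\qquad\text{for }n^2<D .
\end{equation}
Then $Z_m$ is spread, whatever the dimension $d$ in \eqref{spread}.
\end{lemma}

\begin{proof}
The set where $v_p(D-x^2)\geq j$ has measure $O(p^{-\lceil j/2\rceil})$, so $\gamma_p=1+O(1/p)$. The set where this valuation is zero has measure at least $1/3$, so $\gamma_p\geq1/3$.

After rescaling $\xi_m$ we may assume $c_i\in\Z^d$ in \eqref{spread}. Put $\Phi(n)=|\sum_ie(n\,\xi_m\cdot c_i)|^2$. Implied constants below do not depend on $J$, $c_i$, or $\xi$, although the terms $o(1)$ may. By Dirichlet's theorem there is $s\leq D^{1/20}$ with $\dist(s\xi_m,\Z^d)\lesssim D^{-1/(20d)}$. Set
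\[
R=s\prod_{p\leq\sqrt{\log D}}p^3=sD^{o(1)},\qquad Y=\lfloor D^{1/(40d)}\rfloor .
\]
Then $\Phi$ varies by $o(1)$ on any progression of difference $R$ and length $Y$.

For $p^l\,\|\,R$ and $v=v_p(D-x^2)$, define
\[
G_p(x)=\begin{cases}F(p^v)&\text{if }v<l,\\ C_0(2l+1)^2&\text{if }v\geq l,\end{cases}
\]
where $C_0$ is a large absolute constant. This depends only on $x$ modulo $p^l$. Let $G=\prod_{p\mid R}G_p$ and $\Gamma=\prod_{p\leq D,\,p\nmid R}\gamma_p$. We claim that for $|x|\lesssim\sqrt D$, omitting zeros of the polynomial,
\begin{equation}\label{prog}
\sum_{Y<t\leq2Y}F(|D-(x+Rt)^2|)\lesssim Y\,\Gamma\, G(x).
\end{equation}

Write $D-(x+Rt)^2=gP(t)$ with $P$ primitive, so that $g\mid R^2$. Consider the factor of $F$ at each prime $p$.
\begin{itemize}
\item If $p\nmid R$, it is $F(p^{v_p(P(t))})$, which has mean $\gamma_p$.
\item If $p\mid R$ and $v<l$, it is the constant $G_p(x)$.
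\item If $p\mid R$ and $v\geq l$, it is at most $(2l+1)^2(v_p(P(t))+1)^2$. The second factor has mean at most $C_0$, since $v_p(P)\geq j$ on a set of measure $O(p^{-j/2})$.
\end{itemize}
Take out the constants and apply Theorem \ref{T:H} to the multiplicative function that remains. As $\sum_{Y<p\leq D}1/p\lesssim1$, this proves \eqref{prog}.

Let $\overline G_p$ and $\overline G$ be the means of $G_p$ and $G$. For $p\leq\sqrt{\log D}$ we have $l\geq3$, and hence $\overline G_p=\gamma_p+O(p^{-2})$. The other primes dividing $R$ satisfy $\overline G_p=\gamma_p+O(1/p)$. There are $O(\log D)$ of them, so their reciprocals have bounded sum. Therefore $\Gamma\overline G\lesssim\prod_{p\leq D}\gamma_p$.

Cover $[-\sqrt D,\sqrt D]$ by an interval $I$ of length $O(\sqrt D)$ made of blocks of $RY$ integers. Summing \eqref{prog} over the progressions in these blocks and using \eqref{major}, we find
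\[
\E\,\Phi(Z_m)\lesssim\frac1{|I|\overline G}\sum_{n\in I}G(n)\Phi(n)+o(1).
\]
There are integers $b_{ij}$ with $\xi_m\cdot(c_i-c_j)=b_{ij}/s+o(1/R)$. Expanding $\Phi$ and summing over each period of $G$ gives
\begin{equation}\label{bessel}
\E\,\Phi(Z_m)\lesssim J+\sum_{i\neq j}\frac{|\widehat G(b_{ij}/s)|}{\overline G}+o(1),
\end{equation}
where $\widehat G(\beta)=R^{-1}\sum_{x\bmod R}G(x)e(\beta x)$.

The quotient $|\widehat G(\beta)|/\overline G$ is a product over $p\mid R$ of factors at most one. Suppose that $p^a$ exactly divides the reduced denominator of $\beta$. If $a=1$, the factor at $p$ is $O(1/p)$, since $G_p=1$ where $v=0$. If $a\geq2$, then $G_p1_{v<a-1}$ has period $p^{a-1}$ and contributes nothing, so the factor is $O(a^2p^{-(a-1)/2})$. Thus there is $r_0=r_0(J)$ such that the quotient is at most $1/J$ whenever the reduced denominator exceeds $r_0$.

Take $r=r_0!$. For $i\neq j$ the fraction $b_{ij}/s$ tends to a point outside $r^{-1}\Z$, so its reduced denominator eventually exceeds $r_0$. Now \eqref{bessel} gives \eqref{spread}.
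\end{proof}

\begin{prop}\label{P:sphere}
For $m\in\cM_c$ let $y_m$ be uniform on $\{y\in\Z^3:|y|^2=m\}$. Then $h\cdot y_m$ is spread for every nonzero $h\in\Q^3$.
\end{prop}

\begin{proof}
Assume $h\in\Z^3$, and let constants depend on $h$ and $c$. Put $D=|h|^2m$, and let $\psi$ be the character of $K=\Q(\sqrt{-|h|^2})$.

A point $y$ of the sphere with $h\cdot y=n$ is determined by $h\times y$, which is a vector of squared length $D-n^2$ in $h^\perp\cap\Z^3$. This lattice is similar to a sublattice of $\cO_K$. So for $n^2<D$ there are $O(F(D-n^2))$ such points, where $F(p^j)=j+1$ at a fixed finite set of bad primes, including those dividing $2|h|^2$, and $F(p^j)=\sum_{i=0}^j\psi(p)^i$ at the others. At most two points have $n^2=D$.

At a good prime,
\[
\gamma_p=1+\frac{\psi(p)+\kappa(p)}p+O(p^{-2}),\qquad
\kappa(p)=\begin{cases}\chi_m(p)&\text{if }p^2\nmid m,\\ 1&\text{if }p^2\mid m.\end{cases}
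\]
Indeed, if $p^2\nmid m$, then $D-x^2$ has $1+\psi(p)\chi_m(p)$ roots modulo $p$, and $F(p)=1+\psi(p)$. If $p^2\mid m$, then the valuation is $2$ on a set of measure $1/p+O(p^{-2})$, and $F(p^2)=2+\psi(p)$. The products $\prod_{p\leq D}(1+\psi(p)/p)$ are bounded. So \eqref{major} follows once the number $r_3(m)$ of points on the sphere is shown to satisfy
\begin{equation}\label{r3}
r_3(m)\gtrsim\sqrt m\prod_{p\leq m}\Big(1+\frac{\kappa(p)}p\Big).
\end{equation}

Gauss's class number formula and the formula for odd square factors \cite{Gro,HS} give, for admissible $m$,
\[
r_3(m)\asymp\sqrt m\,L(1,\chi_m)\prod_{p^2\mid m}\Big(1+\frac{1-\chi_m(p)}p\Big).
\]
For $m\in\cM_c$ we have $|L'/L(\sigma,\chi_m)|\lesssim\log m$ on $1\leq\sigma\leq2$, by \cite[Theorem 11.4]{MV}. Hence
\[
L(1,\chi_m)\asymp L(1+1/\log m,\chi_m)\asymp\prod_{p\leq m}(1+\chi_m(p)/p).
\]
This proves \eqref{r3}, and Lemma \ref{L:sieve} applies.
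\end{proof}

\begin{proof}[Proof of Theorem \ref{T:three}(i)]
By Proposition \ref{P:sphere} and Lemma \ref{L:outer}, some family $Oy_m$ is $\eta$-dispersed. Let $q$ clear the denominators of $O$, and let $\nu_m$ be the law of $qOy_m$. Compactness of $\R^3/\Z^3$ gives the stated uniformity in $\xi$.
\end{proof}

\section{New Decay Properties for Means over Similitudes}

To move a whole simplex we need random similitudes in place of random vectors. We identify $\Q^4$ with the rational quaternions $\mathbb H$, with basis $1,\mathbf i,\mathbf j,\mathbf k$, and $\Q^3$ with the pure quaternions.

\begin{prop}\label{P:sim}
Let $(d,\cM)$ be as in one of the cases of Theorem \ref{T:main}. For every finite $W\subset\Q^d\setminus\{0\}$ and $\eta>0$ there is a family of matrices $M_m$, $m\in\cM$, such that $M_m^TM_m=mI$ and $M_mw$ is $\eta$-dispersed for all $w\in W$.
\end{prop}

\begin{proof}
It suffices to find random integer matrices $H_m$ with $H_m^TH_m=mI$ such that
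\begin{equation}\label{entry}
h\cdot H_mw\text{ is spread for all nonzero }h,w\in\Pi .
\end{equation}
To see this, choose a rational rotation $S_0$ so that no vector of $S_0W$ is orthogonal to $\Pi$. Let $S$ be uniform on $n$ rational rotations acting only in $\Pi$, and put $M_m=OH_mSS_0$ with independent factors. By Cauchy--Schwarz,
\[
|\E\,e(\xi\cdot M_mw)|^2\leq\E\,e\big(\xi\cdot OH_m(S-S')S_0w\big).
\]
The vector $w'=(S-S')S_0w$ lies in $\Pi$ and vanishes with probability $1/n$. Take $n\geq2/\eta^2$, and use Lemma \ref{L:outer} to make $OH_mw'$ an $\eta^2/2$-dispersed family for each nonzero value of $w'$.

We now verify \eqref{entry} in each case, taking $h$ and $w$ to be integral.

\smallskip
\emph{Case (a).} Let $m=\lambda^2$. Fix parities for $t=(t_1,t_2)$ so that $\lambda-|t|^2\equiv1$ or $2\bmod4$, and let $t$ be uniform among the integer points of $[0,\sqrt\lambda/2]^2$ with these parities. By the three squares theorem, $t$ extends to a vector $u\in\Z^d$ with $|u|^2=\lambda$. Put $H_m=\lambda I-2uu^T$. Then $H_m^TH_m=\lambda^2I$ and
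\[
h\cdot H_mw=\lambda\, h\cdot w-2(t\cdot h)(t\cdot w).
\]
The last term is a fixed nonzero quadratic form in $t$. By Weyl's inequality there is $r=r(J,h,w)$ such that $\limsup|\E\,e(\beta_m\,h\cdot H_mw)|\leq1/J$ whenever $\beta_m\to\beta\notin r^{-1}\Z$. So \eqref{spread} holds with $C=2$.

\smallskip
\emph{Case (b).} Let $z=t_1+t_2\mathbf i$, with $t$ uniform in $\Z^2\cap[0,\sqrt m/2]^2$. Choose integer quaternions $a,b$ with $|a|^2=m$ and $|b|^2=m-|z|^2$. On $\mathbb H^{d/4}$ define
\[
H_m(x_1,x_2,x_3,\dots)=(x_1z-\bar bx_2,\ bx_1+x_2\bar z,\ ax_3,\ \dots).
\]
The cross terms in the squared norm cancel, so $H_m^TH_m=mI$. Moreover $h\cdot H_mw=h\cdot(wz)$ is a fixed nonzero linear form in $t$, which is spread.

\smallskip
\emph{Case (c).} Consider $t\in\{0,2\}$ if $m\equiv1,2\bmod4$, and $t\in\{1,3\}$ if $m\equiv3\bmod4$. The two numbers $m-t^2$ are admissible and differ by $4$ or $8$. For large $m$ their product is not a square, so by \eqref{landau} one of them lies in $\cM_{c_0}$. For that $t$, let $y$ be a uniform pure integer quaternion with $|y|^2=m-t^2$, and put $H_mx=(t+y)x\mathbf j$. The quaternion $h'=h\,\overline{w\mathbf j}$ is pure and nonzero, and $h\cdot H_mw=h'\cdot y$. Apply Proposition \ref{P:sphere}.

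\smallskip
\emph{Case (d).} Let $m=\lambda^2$ with $\lambda$ odd. Let $a$ be uniform among the $8\sum_{s\mid\lambda}s$ integer quaternions with $|a|^2=\lambda$, and put $H_mx=ax\bar a$. Set $D=|h|^2|w|^2\lambda^2$. We count the $a$ with $h\cdot(aw\bar a)=n$. If $n^2=D$, then $a$ lies in one of at most two fixed rational planes, which allows $\lambda^{o(1)}$ values. So assume $n^2<D$.

The algebra $L=\Q(h)\otimes\Q(w)$ acts on $\mathbb H$ by left and right multiplication, and $\mathbb H$ is free of rank one over it. Conjugation in both factors of $L$ gives the adjoint. Its fixed algebra is $L^+=\Q[\omega]$, where $\omega=h\otimes w$ and $\omega^2=|h|^2|w|^2$. Define $\mathfrak n(a)\in L^+$ by $\operatorname{tr}_{L^+/\Q}(z\,\mathfrak n(a))=(za)\cdot a$ for $z\in L^+$. Then
\[
\mathfrak n(xa)=x\bar x\,\mathfrak n(a)\quad(x\in L),\qquad \mathfrak n(a)=\frac{\lambda\omega-n}{2\omega}.
\]
Fix $a_0$ such that $\cO_La_0$ contains all integer quaternions. Writing $a=xa_0$, we see that $x\bar x$ is a fixed invertible multiple of $\lambda\omega-n$, an element of norm $n^2-D$. Two solutions $x$ generating the same ideal differ by one of $O(1)$ roots of unity. It remains to count ideals of $\cO_L$ with given relative norm, one prime $p$ at a time.

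Let $v=v_p(D-n^2)$, and let $\psi,\psi'$ be the characters of $\Q(h),\Q(w)$. The local count is $O((v+1)^2)$ at a fixed finite set of bad primes and at most $(v+1)^2$ at the others. At good primes it is known exactly in two situations.
\begin{itemize}
\item If $p\nmid\lambda$ and $v\geq1$, then $p$ splits in $L^+$, and only one prime above it divides $\lambda\omega-n$. The count is $\sum_{i=0}^v\psi(p)^i$.
\item If $p\mid\lambda$ and $v=2$, then $\lambda\omega-n$ is $p$ times a local unit. The count is $2+\psi(p)+\psi'(p)$.
\end{itemize}
Define $F(p^v)$ by these two formulas where they apply, and as $(v+1)^2$ otherwise. There are then $O(F(D-n^2))$ values of $a$. As in Proposition \ref{P:sphere}, at good primes
\[
\gamma_p=1+\frac{\psi(p)+\psi'(p)+1_{p\mid\lambda}}p+O(p^{-2}).
\]
Hence $\sqrt D\prod_{p\leq D}\gamma_p\lesssim\lambda\prod_{p\mid\lambda}(1+1/p)\leq\sum_{s\mid\lambda}s$. This gives \eqref{major}, and Lemma \ref{L:sieve} applies.
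\end{proof}

\section{New Bounds for Simplex Means}

We now bound means over copies of a simplex by means over single edges. When $k<d$, each vertex can be rotated about the earlier ones. When $k=d$ the last vertex cannot, and we need one random rotation that leaves room to turn about many prescribed axes at once.

\begin{lemma}\label{L:diffuse}
Let $d\geq4$ and $\eta>0$. Take finitely many pairs $(V,x)$, where $V\subset\Q^d$ is a subspace of dimension at most two and $x\in\Q^d\setminus V$. There is a random rotation $U$ such that, for each pair,
\[
\mathbb P(Ux=U'x)\leq\eta ,
\]
where $U'$ is a copy of $U$ that is conditionally independent given the restriction $U|_V$.
\end{lemma}

\begin{proof}
After a preliminary rational rotation, the coordinate projection to $\Q^4$ is injective on every $V+\Q x$. We may then use rotations acting only in $\Q^4$. By Jensen's inequality, conditioning on more information can only increase the probability in question. So we may assume that $d=4$ and $\dim V=2$.

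Let $\cO$ be the Hurwitz order, which has $24\sum_{s'\mid s}s'$ elements of each odd norm $s$. For odd squarefree $q$, the set $\Omega(q)=\{(a,b)\in\cO^2:|a|^2|b|^2=q\}$ therefore has size
\begin{equation}\label{omega}
|\Omega(q)|=24^2\prod_{p\mid q}2(p+1).
\end{equation}
Fix $c\in\cO$ of norm $q$. Let $(a,b)$ be uniform in $\Omega(q)$, and put $Uz=c^{-1}azb$. The rotation $U$ is determined by $U|_V$ and $Ux$. It in turn determines $(a,b)$ up to sign, because $q$ is squarefree. It thus suffices to show that, with high probability, many elements of $\Omega(q)$ have the same restriction to $V$ as $(a,b)$.

Let $z_1,z_2$ be a basis of $V$. Then $V=Kz_1$ for the imaginary quadratic field $K=\Q(z_2z_1^{-1})$. For $\pi\in K$ put $\pi^*=z_1^{-1}\pi z_1$, so that $\pi z=z\pi^*$ for all $z\in V$. The elements $\pi\in K$ with $\pi,\pi^*\in\cO$ form an order. The set $\mathcal P_V$ of odd primes $p$ that are norms of elements $\pi_p$ of this order has positive Dirichlet density \cite[Theorem 9.12]{Cox}.

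If $p\in\mathcal P_V$ and $b=\pi_p^*b_1$ with $b_1\in\cO$, then $(a\pi_p,b_1)$ lies in $\Omega(q)$ and has the same restriction to $V$. Different primes give different pairs. The $\pi_p^*$ commute and have coprime norms, so $b$ is left divisible by several of them exactly when it is left divisible by their product. By \eqref{omega}, the events $b\in\pi_p^*\cO$, for $p\in\mathcal P_V$ dividing $q$, are therefore independent with probabilities $1/(2p+2)$. Let $q$ be the product of the odd primes up to $N$. As $N\to\infty$, the number of these events that occur tends to infinity in probability, for each $V$.
\end{proof}

Below, $T^x$ denotes the action on functions of a measure preserving $\Z^d$-action on a probability space.

\begin{prop}\label{P:simplex}
Let $\{v_0=0,v_1,\dots,v_k\}\subset\Z^d$ be a $k$-simplex, where $k<d$ or $d\geq4$, and let $\eta>0$. There are a random rotation $U$, an integer $s$, and a finite set $W\subset s^{-1}\Z^d\setminus\{0\}$ with the following property. For every action $T$, every random matrix $M$ with entries in $s\Z$ that is independent of $U$, every $1\leq j\leq k$, and all real $f_0,\dots,f_j$ bounded by one,
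\[
\Big|\E\int\prod_{i=0}^jT^{MUv_i}f_i\Big|\leq\eta+\max_{w\in W}\big|\E\langle T^{Mw}f_j,f_j\rangle\big|^{1/8}.
\]
\end{prop}

\begin{proof}
Call the left side $I$ and the maximum $\theta^{1/8}$, so that $\theta\leq1$. Only finitely many rational vectors occur below. We let $s$ clear their denominators, and let $W$ consist of the nonzero ones.

Fix a large $n$, and put $V_i=\spn(v_1,\dots,v_i)$. For $i\leq k'=\min(k,d-1)$, let $R_i$ be uniform on $n$ rational rotations that fix $V_{i-1}$ pointwise and send $v_i$ to distinct points. Set
\[
U=U_2U_1R_1R_2\cdots R_{k'},
\]
with independent factors. The rotations $U_1,U_2$ are chosen below if $k=d$, and are the identity otherwise. Note that $Uv_i=U_2U_1R_1\cdots R_iv_i$ for $i\leq k'$.

Suppose first that $j<d$. Only the last function depends on $R_j$, so Cauchy--Schwarz gives
\[
I^2\leq\E\langle T^{Mw}f_j,f_j\rangle\leq\frac1n+\theta,\qquad w=U_2U_1R_1\cdots R_{j-1}(R_j-R_j')v_j .
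\]

Now let $j=d$. Write $a=v_{d-1}$, $b=v_d$, $f=f_{d-1}$, $g=f_d$, $R=R_1\cdots R_{d-2}$, and $\rho=R_{d-1}$. Thus $\rho$ rotates the plane $P=V_{d-2}^\perp$, and the projections of $a,b$ to $P$ are independent. For $\mathbf x=(x_0,x_1,x_2,x_3)$ define
\[
\Lambda(\mathbf x)=\E_{M,U_2}\int T^{MU_2x_0}f\;T^{MU_2x_1}g\;T^{MU_2x_2}f\;T^{MU_2x_3}g .
\]
This is unchanged by translations of $\mathbf x$. Duplicating $\rho$ by Cauchy--Schwarz, we get
\begin{equation}\label{four}
I^2\leq\E\,\Lambda\big(U_1R(\rho a,\rho b,\rho'a,\rho'b)\big).
\end{equation}

For any finite list of affinely independent quadruples, we can choose $U_2$ so that
\begin{equation}\label{tetra}
|\Lambda(\mathbf x)|^2\leq\frac1n+\theta
\end{equation}
for all of them. Indeed, apply Lemma \ref{L:diffuse} with $V=\spn(x_1-x_0,x_2-x_0)$ and $x=x_3-x_0$. After translating $x_0$ to the origin, the first three factors depend only on $M$ and $U_2|_V$. Cauchy--Schwarz then bounds $|\Lambda(\mathbf x)|^2$ by $\E\langle T^{M(U_2-U_2')x}g,g\rangle$, which gives \eqref{tetra}.

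\smallskip
\emph{The case $a-b\notin P$.} Let $U_1$ be the identity. If $\rho\neq\rho'$, then $(\rho-\rho')a$ and $(\rho-\rho')b$ span $P$, while $\rho(a-b)\notin P$. So the quadruple in \eqref{four} is affinely independent, and $I^2\leq1/n+(1/n+\theta)^{1/2}$.

\smallskip
\emph{The case $a-b\in P$.} The quadruple is now planar, and one more step is needed. For each value of $(R,\rho)$, let $\ell$ be the line spanned by $R\rho(b-a)$, and pick $x\in RP\setminus\ell$. Choose $U_1$ by Lemma \ref{L:diffuse} for all these pairs $(\ell,x)$, with $\eta=1/n$.

Translate the quadruple in \eqref{four} by $-U_1R\rho a$. Its first two points then depend only on $R$, $\rho$, and $U_1|_\ell$. Condition on these and on $M,U_2$, and duplicate $(U_1,\rho')$ by Cauchy--Schwarz. This gives $I^4\leq\E\,\Lambda(\mathbf x)$, where
\begin{align*}
x_0&=U_1R(\rho'a-\rho a),& x_1&=U_1R(\rho'b-\rho a),\\
x_2&=U_1'R(\rho''a-\rho a),& x_3&=U_1'R(\rho''b-\rho a).
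\end{align*}

If the planes $U_1RP$ and $U_1'RP$ coincide, then $U_1'x$ is $U_1x$ or its reflection in $U_1\ell$. By Cauchy--Schwarz the second event is no more likely than the first. So, outside an event of probability $5/n$, these planes meet only in $U_1\ell$, and $\rho,\rho',\rho''$ are distinct.

We claim that $\mathbf x$ is then affinely independent. Otherwise the lines $x_0x_1$ and $x_2x_3$ meet, possibly at infinity. They lie in the two planes, so they meet on $U_1\ell$. Let $\tau$ be the line through $a$ and $b$. Since $U_1=U_1'$ on $\ell$, the lines $\rho\tau,\rho'\tau,\rho''\tau$ are concurrent or parallel. This is impossible: $\tau$ misses the center of rotation in $a+P$, so they are three distinct tangents to a circle.

Hence $I^4\leq5/n+(1/n+\theta)^{1/2}$ by \eqref{tetra}. In every case, taking $n$ large completes the proof.
\end{proof}

\section{New Density Theorems}

\begin{proof}[Proof of Theorem \ref{T:main} and Theorem \ref{T:three}(ii)]
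Furstenberg's correspondence principle \cite{Fur} gives an action $T$ and an indicator function $f$ with $\int f\geq\delta$, such that $A$ contains a copy of $\{x_0,\dots,x_k\}$ whenever $\int\prod_iT^{x_i}f>0$.

Translate $\Delta$ so that $v_0=0$, and fix a small $\eta=\eta(\delta,k)$. Take $U,s,W$ from Proposition \ref{P:simplex}, and then $M_m$ from Proposition \ref{P:sim}. Multiply $M_m$ by an integer $q_1$ so that its entries lie in $s\Z$. Let $r$ be valid in the definition of $\eta$-dispersed for all the rescaled families $M_mw$, $w\in W$. None of these choices depends on $A$.

Let $f_Q$ be the conditional expectation of $f$ on the $Q\Z^d$-invariant sets. The functions $f_{r^i}$ form a martingale. So for some $Q=r^i$ with $0\leq i\leq1/\eta$ we have $\|f_{Qr}-f_Q\|_2^2\leq\eta$. Put $g=f-f_Q$, and let $\varsigma$ be its spectral measure for the action $x\mapsto T^{Qx}$. The $\varsigma$-mass of $r^{-1}\Z^d/\Z^d$ is $\|f_{Qr}-f_Q\|_2^2\leq\eta$. By Fatou's lemma, for each $w\in W$,
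\begin{equation}\label{edge}
\limsup\big|\E\langle T^{QM_mw}g,g\rangle\big|\leq\int\limsup|\E\,e(\xi\cdot M_mw)|\,d\varsigma(\xi)\leq2\eta .
\end{equation}

Let $x_i=QM_mUv_i$. These points form a copy of $Qq_1\sqrt m\,\Delta$ in $Q\Z^d$. Since $f_Q$ is invariant under $Q\Z^d$,
\[
\int\prod_{i=0}^kT^{x_i}f=\int f\,f_Q^k+\sum_{j=1}^k\int f\,f_Q^{k-j}\Big(\prod_{0<i<j}T^{x_i}f\Big)T^{x_j}g .
\]
The first term equals $\int f_Q^{k+1}\geq\delta^{k+1}$. By Proposition \ref{P:simplex} and \eqref{edge},
\[
\liminf\E\int\prod_{i=0}^kT^{x_i}f\geq\delta^{k+1}-k\big(\eta+(2\eta)^{1/8}\big)>0 .
\]
This proves Theorem \ref{T:main} with $q=Qq_1\leq r^{1/\eta}q_1$.

For Theorem \ref{T:three}(ii), replace $M_mw$ in \eqref{edge} by a vector $y$ with law $\nu_m$. We obtain $\liminf\E\langle T^{Qy}f,f\rangle\geq\delta^2-2\eta>0$.
\end{proof}

The next statement shows that the conditions on $d$ and on the power of $2$ cannot be dropped.

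\begin{prop}\label{P:sharp}
Let $b=3$ if $d=2$, and $b=2$ if $d=3,4$. There is $A\subset\Z^d$ with $d^*(A)>0$ that, for every $q$, omits infinitely many of the distances $qb^j$.
\end{prop}

\begin{proof}
Choose $\alpha$ such that $b^j\alpha$ is dense modulo one. For some cube $B\subset\R^d/\Z^d$ of side $1/(4d)$, the set $A=\{x\in\Z^d:\alpha x\in B\}$ has positive upper density. If $y\in\Z^d$ and $|y|=qb^{j+1}$, then reduction modulo $3$ or $8$ shows that $y\in b^j\Z^d$. When $b^j\alpha$ is close to $1/(2qb)$ modulo one, $\alpha y$ is therefore close to $y/(2|y|)$ modulo $\Z^d$. That point has a coordinate at distance at least $1/(2\sqrt d)$ from $\Z$, so $y\notin A-A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eucl}]
Let $\Delta=\{v_0=0,\dots,v_d\}$ and $\delta=d^*(A)$, and let $\lambda\to\infty$. Choose cubes $B$ whose sides divided by $\lambda$ tend to infinity and on which the density of $A$ tends to $\delta$. Regard $B$ as a torus of measure one, and put $f=1_{A\cap B}$ and $g=f-\delta$.

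The density of $A$ is at most $\delta+o(1)$ on every cube of side $\sqrt\lambda$, and $\int g=o(1)$. So the averages of $g$ at that scale tend to zero in $L^1$, and hence in $L^2$. It follows that $\widehat g$ has $\ell^2$ mass $o(1)$ on $|\xi|\leq\lambda^{-2/3}$. By the decay of the Fourier transform of surface measure,
\begin{equation}\label{cont}
\sup_{U\in SO(d)}\Big\|\int g(\cdot+\lambda URw)\,d\kappa(R)\Big\|_2\to0
\end{equation}
for every $w\neq0$ and every smooth probability density $\kappa$ on $SO(d)$.

Consider the mean of $\prod_if(x+\lambda Uv_i)$ over $(x,U)\in B\times SO(d)$. Configurations that wrap around $B$ contribute $o(1)$. By telescoping, it suffices to show for each $j\geq1$ that the mean of
\[
g(x+\lambda Uv_j)\prod_{i<j}f(x+\lambda Uv_i)
\]
tends to zero. For $j<d$, this follows from \eqref{cont} and Cauchy--Schwarz over the rotations fixing $v_1,\dots,v_{j-1}$, as in \cite{Bourgain}.

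Let $j=d$, $a=v_{d-1}$, and $b=v_d$. The group $\mathcal G$ of motions $z\mapsto Rz+t$ acts unitarily on $L^2(B\times SO(d))$ through $(x,U)\mapsto(x+\lambda Ut,UR)$. Call this representation $\pi$, and put $\Psi(x,U)=f(x+\lambda Ua)g(x+\lambda Ub)$. Let $K_0$ and $K_1$ be the pointwise stabilizers of $\{a,b\}$ and $\{v_0,\dots,v_{d-2}\}$. Let $P_0,P_1$ be the projections on their invariant vectors. Our mean is at most $\|P_1\Psi\|$ in absolute value. Since $P_0\Psi=\Psi$ and $\|\Psi\|\leq1$, the spectral theorem gives
\begin{equation}\label{power}
\|P_1\Psi\|^{2N}\leq\langle(P_0P_1P_0)^N\Psi,\Psi\rangle\leq\|\pi(\nu)\Psi\|,
\end{equation}
where $\nu$ is the corresponding convolution of Haar measures.

The connected groups $K_0,K_1$ generate $\mathcal G$. Indeed, $K_1$ moves the direction of $a-b$, and $SO(d-1)$ is a maximal connected subgroup of $SO(d)$. So the group they generate has linear part $SO(d)$, and it contains either all translations or no nontrivial one. In the second case it is compact and has a fixed point. That point would lie on the line $ab$ and in the affine span of $v_0,\dots,v_{d-2}$, contrary to affine independence.

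For large $N$ the product map $(K_0\times K_1)^N\to\mathcal G$ therefore has full rank somewhere. Being analytic, it has full rank almost everywhere, so $\nu$ is absolutely continuous. Given $\epsilon>0$, choose a smooth probability density $\kappa$ on the rotations about $a$, supported so near the identity that $\|\nu*\kappa-\nu\|_1<\epsilon$. Then $\|\pi(\nu)\Psi\|\leq\epsilon+\|\pi(\kappa)\Psi\|$, and the last term tends to zero by \eqref{cont}. Together with \eqref{power}, this completes the proof.
\end{proof}

\end{document}
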